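# The critical order for comparison in nonlocal Isaacs equations with state-dependent kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the comparison principle for degenerate nonlocal Isaacs equations with kernels $k(x,z)|z|^{-n-\sigma}$. Suppose that $k^{1/p}$ is Lipschitz in $x$ and that $k$ has $N\ge0$ scale-invariant derivatives in $z$. We prove that comparison holds below the order
$$q(p,N)=\min\Big\{p,\ \frac{p(N+3)}{2p+N}\Big\}$$
and can fail above it. For kernels smooth in both variables, comparison therefore holds for every $\sigma<2$. For the class of kernels smooth in $x$ and measurable in $z$, it holds if and only if $\sigma\le 3/2$. We assume no ellipticity, symmetry, convexity, coercivity or Lévy–Itô structure.

## 1. The problem and the results

Let $0<\sigma<2$, let $\nu(dz)=|z|^{-n-\sigma}dz$, and let $\Omega\subset\mathbb R^n$ be open. Put
$$\mathcal Ru(x,P;z)=u(x+z)-u(x)-\mathbf 1_{|z|<1}P\cdot z,\qquad L_ku(x)=\int \mathcal Ru(x,Du(x);z)\,k(x,z)\,\nu(dz).$$
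With arbitrary index sets, consider
$$\sup_\alpha\inf_\beta\big\{-L_{k^{\alpha\beta}}u-b^{\alpha\beta}\cdot Du+c^{\alpha\beta}u+f^{\alpha\beta}\big\}=0\quad\text{in }\Omega.\tag{1}$$
Uniformly in the indices, we assume that $b,c,f$ are bounded, $b$ is Lipschitz, $c$ and $f$ are uniformly continuous, and $c\ge\lambda>0$.

Fix a real number $p\ge1$ and an integer $N\ge0$. Each $k=k^{\alpha\beta}$ is nonnegative and Borel, is $C^N$ in $z\neq0$ if $N\ge1$, and satisfies
$$|k(x,z)^{1/p}-k(y,z)^{1/p}|\le \ell|x-y|,\tag{K1}$$
$$|D_z^jk(x,z)|\le\Lambda|z|^{-j}\qquad(0\le j\le N).\tag{K2}$$
For $N=0$, the kernel is only bounded and measurable in $z$. No positive lower bound is imposed.

We use the standard notion of viscosity solution [3, 6]. A bounded upper semicontinuous $u$ on $\mathbb R^n$ is a *subsolution* if the following holds. Suppose that $x\in\Omega$, $0<\rho<1$, $\varphi\in C^2(\overline{B_\rho(x)})$, and $u-\varphi$ attains its maximum over $B_\rho(x)$ at $x$. Then the left side of (1) is at most $0$ at $x$, with $Du$ replaced by $P=D\varphi(x)$ and $L_ku$ replaced by
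$$\int_{|z|<\rho}\mathcal R\varphi(x,P;z)\,k\,d\nu+\int_{|z|\ge\rho}\mathcal Ru(x,P;z)\,k\,d\nu .$$
Supersolutions are defined symmetrically.

### Previous results

Comparison is classical for operators of order less than one (Soner [15], Sayah [14]). It is also classical for operators in Lévy–Itô form, where $x$ enters through a Lipschitz jump map [1, 3, 9]. Beyond these cases, the best results I know are the following.

- Mou and Święch [12] prove comparison when a competing function has additional regularity. This yields uniqueness for classes of uniformly elliptic equations; see also [6].
- Guillen, Mou and Święch [6] prove comparison when the Lévy measures are Lipschitz in an optimal transport metric. They verify this for general Lipschitz kernels when $\sigma<1$, and identify higher order operators not of Lévy–Itô form as the case where comparison is unknown. Della Corte, Fuchs, Kraaij and Nendel [5] work under a related coupling hypothesis.
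- Ciomaga, Lê, Ley and Topp [4] treat all orders, but require a coercive superlinear gradient term. They describe comparison for general state-dependent operators as one of the most important open questions in the field.

### New results

Write $q=q(p,N)$. Thus $q=p$ if $p\le3/2$, and $q=p(N+3)/(2p+N)$ otherwise.

**Theorem 1 (comparison).** *Let $\sigma\le q$ and $(p,\sigma)\ne(\frac32,\frac32)$. If $u$ is a subsolution and $v$ is a supersolution of (1), and $u\le v$ outside $\Omega$, then $u\le v$ in $\mathbb R^n$.*

**Theorem 2 (sharpness).** *Let $q<\sigma<2$, $n\ge1$ and $\Omega=(-1,1)\times\mathbb R^{n-1}$. There is an equation (1) satisfying the assumptions above, with $b=0$ and $c=\lambda$, that has a bounded uniformly continuous subsolution $u$ and supersolution $v$ with*
$$u=v\ \text{ outside }\Omega,\qquad u>v\ \text{ in }\Omega.$$
*If $N=0$ and $\sigma>3/2$, the kernels can be chosen smooth in $x$, with $|D_x^jk|\le k$ for all $j$.*

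To interpret (K1), suppose that $k\ge0$ and $D_xk$ is $(p-1)$-Hölder with constant $K$, where $1<p\le2$. Then $0\le k-t|D_xk|+Kt^p$ for all $t>0$. This gives Glaeser's inequality $|D_xk|\le Ck^{1-1/p}$, and hence (K1). The theorems therefore give the following exact ranges, with all bounds uniform in the indices.

| Regularity in $x$ | Regularity in $z$ | Orders for which comparison always holds |
|---|---|---|
| Lipschitz | measurable, or (K2) with any $N$ | $\sigma\le1$ |
| $C^{1,p-1}$, $1<p<3/2$ | measurable | at least $\sigma\le p$, sharp under (K1) |
| $C^{1,1}$, or even $C^\infty$ | measurable | $\sigma\le3/2$ |
| $C^{1,1}$ | (K2) for every $N$ | all $\sigma<2$ |

In the last row it suffices to have $N\ge(4\sigma-6)/(2-\sigma)$.

There is also an evolution version, in which the Lipschitz constant need not be locally bounded in time.

**Theorem 3.** *Let $\sigma,p,N$ be as in Theorem 1, let $T<\infty$, and consider*
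$$\partial_tu+\sup_\alpha\inf_\beta\{-L_{k^{\alpha\beta}(t)}u+f^{\alpha\beta}(t,x)\}=0\quad\text{in }(0,T)\times\Omega .$$
*Assume that the $f^{\alpha\beta}$ are uniformly bounded and have a common modulus of continuity. Assume that the kernels are continuous in $t$ uniformly in $(\alpha,\beta,x,z)$ and satisfy (K2). Assume that (K1) holds at time $t$ with a finite constant $\ell(t)$, where $\int_0^T\ell^p\,dt<\infty$.*

*Let $u,v$ be a bounded semicontinuous subsolution and supersolution on $[0,T]\times\mathbb R^n$, with $u\le v$ at $t=0$ and outside $\Omega$. Then $u\le v$ for $t<T$.*

The only parameters left undecided are $p=\sigma=3/2$. The counterexamples are nonconvex and have nonsymmetric kernels, so I do not claim sharpness within the convex or symmetric subclasses.

### Method and credit

The closing step and the time envelope in Theorem 3 follow the comparison proof of Luo, Wei and Wen [11, §5.3], for Lévy–Itô equations with time-integrable Lipschitz constants. Their key idea is that the coefficient discrepancy at a doubled maximum need not be small pointwise. It is enough to dominate it by an *envelope with small integral* and to adapt the penalization. Related devices in time go back to Ishii [7].

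Here an analogous envelope appears in the jump variable. A concave penalty creates a favourable gap between the increments of $u$ and $v$. Without ellipticity, this gap does not dominate the discrepancy for every jump. However, it can be small only on a thin set of jumps, and the excess has an envelope with integral of order $|x-y|^q$. As in [11], a one-sided regularity bound then closes the argument. Theorem 3 uses the jump envelope and the time envelope together.

Concave penalties come from Ishii and Lions [8], and from [2] in the nonlocal setting. The exchange of two jumps in (9) is related to the couplings of [10]. The logarithm in the penalty is the Osgood and Yamada–Watanabe device. Building an equation from a two-point property of given functions, as in Section 5, is in the spirit of [13].

## 2. The envelope estimate

We begin with an elementary inequality of Remez type.

**Lemma 4.** *Let $k\ge0$ on an interval $I$, with $|k^{(N)}|\le\Lambda$. If $F\subset I$ is measurable and $|F|\ge|I|/2$, then*
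$$\sup_Ik\le C_N\Big(|I|^{-1}\int_Fk+\Lambda|I|^N\Big).$$

*Proof.* The case $N=0$ is trivial. Otherwise, Chebyshev's inequality shows that $k\le4|I|^{-1}\int_Fk$ on a subset of $F$ of measure at least $|I|/4$. Choose successively $N$ points of this subset at mutual distances at least $|I|/(8N)$. The Lagrange interpolant of $k$ at these points is bounded on $I$ by $C_N|I|^{-1}\int_Fk$. The interpolation error is at most $\Lambda|I|^N$. ∎

**Lemma 5.** *Let $p\ne3/2$. Let $k:[0,1]\to[0,\Lambda]$ satisfy $|k^{(N)}|\le\Lambda$. Let $w:[0,1]\to[0,1]$ be measurable, with*
$$|\{w<\kappa^2\}|\le2\kappa\qquad(0<\kappa\le1).\tag{2}$$
*Then for all $\delta>0$,*
$$\int_0^1\big(\delta k^{1-1/p}-wk\big)\le C(\delta^q+\delta^p),\qquad C=C(p,N,\Lambda).$$

*Proof.* For $t>0$, distinguishing whether or not $k^{1/p}\ge2\delta/t$ gives
$$\delta k^{1-1/p}\le\tfrac12tk+2^{p-1}\delta^pt^{1-p}.\tag{3}$$
By (2), $w>0$ almost everywhere, and the set $\{4^{-j-1}\le w<4^{-j}\}$ contributes at most $C2^{-j(3-2p)}$ to $\int w^{1-p}$. If $p<3/2$, these bounds are summable, and (3) with $t=w$ proves the lemma.

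Now let $p>3/2$ and put $\kappa=\delta^{p/(2p+N)}$, so that
$$\delta^p\kappa^{3-2p}=\kappa^{N+3}=\delta^q.$$
If $\kappa>1/4$, the trivial bound $C\delta\le C\delta^p$ suffices. Otherwise let $E=\{w<\kappa^2\}$. Summing the preceding bounds over $2^{-j}>\kappa$ gives
$$\int_{E^c}\delta k^{1-1/p}\le\tfrac12\int_0^1 wk+C\delta^p\kappa^{3-2p}.\tag{4}$$

Partition $[0,1]$ into intervals $I$ with lengths in $[4\kappa,8\kappa]$. Since $|E|\le2\kappa$, Lemma 4 applies on each of them with $F=I\setminus E$. Therefore
$$\int_Ek\le\sum_I|E\cap I|\sup_Ik\le C\int_{E^c}k+C\kappa^{N+1}\le C_1\Big(\kappa^{-2}\int_0^1 wk+\kappa^{N+1}\Big).$$
Using (3) on $E$ with $t=\kappa^2/C_1$, we obtain
$$\int_E\delta k^{1-1/p}\le\tfrac12\int_0^1 wk+\kappa^{N+3}+C\delta^p\kappa^{3-2p}.$$
Adding (4) completes the proof. ∎

## 3. Two estimates at a doubled maximum

Fix exponents $\max(\sigma-1,0)<\gamma'<\gamma<1$. Let $u,v$ be Borel functions with $|u|,|v|\le S$. Suppose that $(x,y)$ is a global maximum point of
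$$u(x)-v(y)-\Psi(x-y),$$
where $\Psi$ is $C^2$ near $h=x-y$. For a kernel satisfying (K1) and (K2), write
$$d=|h|,\qquad P=D\Psi(h),\qquad k_1=k(x,\cdot),\qquad k_2=k(y,\cdot),$$
$$U(z)=\mathcal Ru(x,P;z),\qquad V(z)=\mathcal Rv(y,P;z).$$
We need to bound
$$\mathcal E_\rho=\int_{|z|\ge\rho}(Uk_1-Vk_2)\,d\nu.$$

By maximality, the *gap* $\Gamma=V-U$ is nonnegative everywhere. For $|z|,|z'|<1$, maximality also gives
$$U(z)-V(z')\le\Theta(z-z'),\qquad\Theta(\xi):=\Psi(h+\xi)-\Psi(h)-P\cdot\xi.\tag{5}$$
In particular, $U(z)\le\Theta(z)$ and $-V(z)\le\Theta(-z)$ for $|z|<1$. Considering the two signs of $k_1-k_2$, we find
$$Uk_1-Vk_2\le-\Gamma\min(k_1,k_2)+\max(U,-V)\,|k_1-k_2|.\tag{6}$$
Finally, (K1) and $k\le\Lambda$ imply
$$|k_1-k_2|\le C\ell d,\qquad |k_1-k_2|\le C\big(\ell d\,k_1^{1-1/p}+(\ell d)^p\big).\tag{7}$$

### The concave penalty

For $0<\varepsilon<1$ and $s_0>0$, define
$$Z(s)=\frac1\gamma+\log\Big(1+\frac1s\Big)+\Big(\frac{s_0}s\Big)^\gamma,\qquad\psi(r)=\varepsilon\int_0^r\frac{ds}{sZ(s)}.$$
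As $s_0\downarrow0$, we have $\psi(\varepsilon)\to\infty$. Fix $s_0$ so that $\psi(\varepsilon)>2S$. Since $0\le-sZ'\le\gamma Z$, the function $\psi$ is increasing and concave, and
$$-s\psi''(s)\ge(1-\gamma)\psi'(s),\qquad s\psi'(s)\big(1+\log(1+1/s)\big)\le\varepsilon,\qquad\psi(s)\le Ks^\gamma,\tag{8}$$
where $K=\varepsilon/(\gamma s_0^\gamma)$.

**Lemma 6.** *Let $p\ne3/2$, $\sigma\le q$, $\Psi=\psi(|\cdot|)$ and $0<d\le1$. Then, for all small $\rho$,*
$$\mathcal E_\rho\le C(1+\ell^p)\varepsilon+C_d\,\rho^{2-\sigma}.$$
*The constant $C$ depends only on $n,\sigma,p,N,\Lambda,\gamma,S$. The constant $C_d$ may also depend on $d$.*

*Proof.* **Step 1: the gap grows along lines.** Let $e=h/d$. By concavity,
$$\Theta(\xi)\le\psi'(d)\big(|h+\xi|-d-e\cdot\xi\big)\le\psi'(d)\min\Big(\frac{|\xi|^2}{2d},\,2|\xi|\Big).$$
Suppose that $z,z+te\in B_1$ and $|t|\le d$. Apply (5) to these two points in both orders and add:
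$$\Gamma(z)+\Gamma(z+te)\ge2\psi(d)-\psi(d+t)-\psi(d-t)\ge\frac{(1-\gamma)\psi'(d)}{2d}\,t^2.\tag{9}$$
The last inequality uses $\psi''\le0$ and the bound $-\psi''(s)\ge(1-\gamma)\psi'(d)/d$ for $0<s\le d$.

**Step 2: one cube.** Take orthonormal coordinates with $e_1=e$, and let $r_0=1/(2\sqrt n)$. For $r=2^{-j}r_0$ with $j\ge1$, the shell $\{r<|z|_\infty\le2r\}$ consists, up to a null set, of $4^n-2^n$ coordinate cubes of side $r$. Fix such a cube $Q$. On it, $r\le|z|\le2\sqrt n\,r<1$. Set
$$r_*=\min(r,d),\qquad G=\frac{(1-\gamma)\psi'(d)r_*^2}{4d},\qquad w=\min(\Gamma/G,1).$$

Consider a segment of length $r$ in $Q$ parallel to $e$, and let $0<\kappa\le 1$. Cover the segment by at most $2r/r_*$ intervals of length at most $r_*$. By (9), the part of each interval where $w<\kappa^2$ has diameter at most $\kappa r_*$. Thus, after rescaling the segment to $[0,1]$, the function $w$ satisfies (2). By (K2), the rescaled $k_1$ satisfies the hypotheses of Lemma 5.

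Step 1 gives $\max(U,-V)\le CGr/r_*$ on $Q$. Also,
$$\Gamma\min(k_1,k_2)\ge Gwk_1-G|k_1-k_2|.$$
Put $\delta=\ell dr/r_*=\ell\max(r,d)$. Since $r/r_*\ge1$, inequalities (6) and (7) yield
$$Uk_1-Vk_2\le G\big(C\delta k_1^{1-1/p}+C\delta^p-wk_1\big)\quad\text{on }Q.$$
The density of $\nu$ on $Q$ lies between $cr^{-n-\sigma}$ and $r^{-n-\sigma}$. Use the lower bound for the negative term and the upper bound for the positive terms. Then apply Lemma 5 on each segment, with a constant multiple of $\delta$. Since $\sigma\le q\le p$ and $\max(r,d)\le1$, we get
$$\int_Q(Uk_1-Vk_2)\,d\nu\le CGr^{-\sigma}(\delta^q+\delta^p)\le C(1+\ell^p)\,d\psi'(d)\min(1,r/d)^{2-\sigma}.$$

**Step 3: summation.** The shells with $r\ge\rho$ contribute at most
$$C(1+\ell^p)\,d\psi'(d)\big(1+\log(1/d)\big)\le C(1+\ell^p)\varepsilon,$$
by (8). The other shells lie in $\{|z|_\infty\le2\rho\}$. There the integrand is at most $\Lambda\psi'(d)|z|^2/d$, so they contribute at most $C_d\rho^{2-\sigma}$.

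The region $|z|_\infty>r_0$ has finite $\nu$-measure. By (6) and (7), it contributes at most $C\ell d\,(S+\psi'(d))$. Comparing the maximum with the value at $(x,x)$ gives $\psi(d)\le2S$, so $d\le\varepsilon$. This last contribution is therefore at most $C\ell\varepsilon$. ∎

### The quadratic penalty

**Lemma 7.** *Suppose that*
$$u(x')-v(y')\le M+K|x'-y'|^\gamma\quad\text{for all }x',y'.\tag{10}$$
*Let $\Psi(h)=\tau^{\gamma-2}|h|^2$ with $0<\tau<1$, and suppose that the doubled maximum is at least $M$. Then*
$$d\le C\tau,\qquad|P|\le C\tau^{\gamma-1},\qquad\mathcal E_\rho\le C\ell\,\tau^{\gamma-\gamma'}.$$
*Here $C$ may depend on $K$, but not on $M,\tau,\rho,\ell$.*

*Proof.* We have $\tau^{\gamma-2}d^2\le Kd^\gamma$, which gives the first two bounds. For $|z|\le\tau$, inequality (5) gives $\max(U,-V)\le\tau^{\gamma-2}|z|^2$. For $\tau<|z|<1$, inequality (10) and $u(x)-v(y)\ge M$ give
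$$\max(U,-V)\le K(d+|z|)^\gamma+|P||z|\le C\tau^{\gamma-1}|z|.$$
Hence $\max(U,-V)\le C\tau^{\gamma-1-\gamma'}|z|^{1+\gamma'}$ on $B_1$. This bound is $\nu$-integrable there because $1+\gamma'>\sigma$. Outside $B_1$ we have $\max(U,-V)\le2S$. Now use (6) and $|k_1-k_2|\le C\ell\tau$. ∎

## 4. Proofs of the comparison theorems

If $p=3/2$ and $\sigma<3/2$, choose $p'\in[\max(1,\sigma),3/2)$. Since $k$ is bounded, (K1) holds for $p'$ with constant $C\ell$, and $q(p',N)=p'\ge\sigma$. We may therefore assume that $p\ne3/2$.

### Proof of Theorem 1

Suppose that $M_0=u(x_0)-v(x_0)>0$ at some point $x_0$.

**Localization.** Let $\chi\ge0$ be smooth, zero on $B_1$, and equal to $\|u\|_\infty+\|v\|_\infty+1$ outside $B_2$. Put $\chi_R=\chi(\cdot/R)$. Uniformly in $x$ and the indices,
$$|L_k\chi_R|+|b\cdot D\chi_R|\le \frac CR+C\int_{|z|\ge1}\min(1,|z|/R)\,d\nu\longrightarrow0.$$
Replace $u$ by $u-\chi_R$, with $R$ large and fixed. Then $u(x)-v(y)<0$ for $|x|\ge2R$, and $M=\max(u-v)\ge M_0$ is attained. The new $u$ is a subsolution of (1) with right side $\lambda M/2$. Let $S$ bound $|u|$ and $|v|$.

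By compactness and semicontinuity, there is $\varepsilon_0>0$ such that $u(x)-v(y)\ge M$ and $|x-y|\le\varepsilon_0$ together imply $x,y\in\Omega$.

Consider a doubled maximum with value at least $M$, with $d\le\varepsilon_0$, and with $\Psi$ smooth near $x-y$. Subtracting the two viscosity inequalities and letting $\rho\downarrow0$ gives
$$\frac{\lambda M}2\le\limsup_{\rho\downarrow0}\ \sup_{\alpha,\beta}\mathcal E_\rho^{\alpha\beta}+Cd|P|+\omega(d).\tag{11}$$
Here $\omega$ is a modulus determined by $c$, $f$ and $S$. The integrals over $|z|<\rho$ have disappeared because they are $O(\rho^{2-\sigma})$ uniformly in the indices.

**A one-sided Hölder bound.** Take $\Psi=\psi(|\cdot|)$ with $\varepsilon<\varepsilon_0$. The doubled maximum is attained, and $d\le\varepsilon$. If its value exceeds $M$, then $d>0$. In that case (11), Lemma 6 and (8) give
$$\lambda M/2\le C(1+\ell^p)\varepsilon+\omega(\varepsilon).$$
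Fix $\varepsilon$ so small that this is false. The doubled maximum then equals $M$, so (10) holds by (8).

**Conclusion.** Now take $\Psi(h)=\tau^{\gamma-2}|h|^2$. By Lemma 7, inequality (11) applies for small $\tau$, and its right side is bounded by a quantity tending to zero with $\tau$. This contradicts $M>0$. ∎

### Proof of Theorem 3

By the Vitali–Carathéodory theorem, there is an integrable lower semicontinuous function $g\ge1+\ell^p$ on $[0,T]$. Choose continuous functions $0\le g_j\uparrow g$. Put
$$A(t)=\eta\int_0^tg+\frac\eta{T-t},$$
and define $A_j$ in the same way from $g_j$. Then $A-A_j\to0$ uniformly.

Suppose that the conclusion fails. Fix $\eta>0$ such that $u-v-A$ is positive somewhere. Localize as above, with error at most $\eta/2$, and let $M=\max(u-v-A)>0$. Consider
$$u(t,x)-v(t,y)-A(t)-\Psi(x-y).\tag{12}$$
By compactness, points where (12) is at least $M$ and $|x-y|\le\varepsilon_0$ have $0<t<T$ and $x,y\in\Omega$, for a suitable $\varepsilon_0>0$ independent of $\Psi\ge0$.

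Assume that all maximum points of (12) have $d\le\varepsilon_0$, and that $\Psi$ is smooth near the corresponding $x-y$. We claim that one of them satisfies
$$\eta\big(1+\ell(t)^p\big)\le\frac\eta2+\limsup_{\rho\downarrow0}\ \sup_{\alpha,\beta}\mathcal E_\rho^{\alpha\beta}+\omega(d),\tag{13}$$
where $\mathcal E_\rho^{\alpha\beta}$ is computed at time $t$.

To see this, maximize
$$u(t,x)-v(s,y)-A_j(t)-\Psi(x-y)-j(t-s)^2.$$
Along a subsequence, the maximum points $(t_j,s_j,x_j,y_j)$ converge to $(t,t,x,y)$, where $(t,x,y)$ maximizes (12). By semicontinuity, $u(t_j,x_j)\to u(t,x)$ and $v(s_j,y_j)\to v(t,y)$.

The time derivatives of the two test functions differ by $A_j'(t_j)$, and $\liminf A_j'(t_j)\ge\eta g(t)$. The corresponding increments $U_j,V_j$ are uniformly bounded, with $\limsup U_j\le U$ and $\liminf V_j\ge V$ pointwise. For fixed $\rho$, dominated convergence gives
$$\int_{|z|\ge\rho}\big[(U_j-U)^++(V-V_j)^+\big]\,d\nu\to0.$$
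The kernels converge uniformly in $(\alpha,\beta,z)$, by continuity in time and by (K1) at time $t$. Subtract the viscosity inequalities, let $j\to\infty$, and then let $\rho\downarrow0$. This proves (13).

Take $\Psi=\psi(|\cdot|)$. If the maximum of (12) exceeds $M$, then (13) and Lemma 6 give
$$\eta\big(1+\ell(t)^p\big)\le\eta/2+C\big(1+\ell(t)^p\big)\varepsilon+\omega(\varepsilon).$$
This is impossible once $C\varepsilon+\omega(\varepsilon)<\eta/2$, whatever the value of $\ell(t)$. Hence (10) holds at each time $t$, with $M+A(t)$ in place of $M$. The quadratic penalty and Lemma 7 now contradict (13) in the same way. ∎

## 5. Proof of Theorem 2

We first take $n=1$.

### 5.1 The two functions

Put $\mu=0$ if $p\le3/2$, and $\mu=p/(2p+N)$ otherwise. Then
$$0\le\mu\le\tfrac12,\qquad p(1-2\mu)\ge\mu N,\qquad q=p(1-2\mu)+3\mu.\tag{14}$$
Since $\sigma>q\ge\mu(N+\sigma)$, we have $N\mu/(1-\mu)<\sigma$. We can therefore choose $m>0$, and then $\theta\in(0,1)$, such that
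$$\frac m{m+1}>\mu,\qquad\theta+mN<\sigma,\qquad\theta<(m+1)(\sigma-q).\tag{15}$$

Let $\Phi(t)=|t|^{-m}$. For $0<|t|\le1$, define
$$u(t)=|t|^\theta\big(\sin\Phi(t)-\tfrac12\big)+\tfrac12,\qquad v(t)=|t|^\theta\big(\sin\Phi(t)+\tfrac12\big)-\tfrac12.$$
Extend both functions continuously to $0$, and by the constant $\sin1$ to $|t|\ge1$. Then
$$u-v=(1-|t|^\theta)^+.$$
Both functions are smooth on $\Omega_*=(-1,1)\setminus\{0\}$. Since $\theta<1$, no $C^2$ function touches $u$ from above or $v$ from below at $0$.

Let $\mathcal C$ be the set of pairs $(k,g)$ with the following properties:

- $k\ge0$ satisfies (K1) and (K2) with $\ell=\Lambda=1$, and vanishes for $|z|>1/2$;
- $g$ is smooth, with $|g^{(j)}|\le1$ for all $j\ge0$.

For the last assertion of Theorem 2, take $p=2$ and $N=0$, and require in addition that $|\partial_x^jk|\le k$ for all $j$. This requirement implies (K1) for every $p$.

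In all cases $\mathcal C$ is convex. For (K1), this follows from Minkowski's inequality.

For $x,y\in\Omega_*$ and $a\in[0,1]$, define
$$J(x,y,a)=\sup_{(k,g)\in\mathcal C}\Big\{a\big(L_ku(x)+g(x)\big)-(1-a)\big(L_kv(y)+g(y)\big)\Big\}\ge0.$$

**Proposition 8.** *The infimum of $J$ is positive.*

### 5.2 Proof of Proposition 8

Suppose that $J\to0$ along a sequence of triples $(x,y,a)$. We omit the sequence index and pass to subsequences freely. Constants do not depend on that index. A *bump* is a nonzero, nonnegative, smooth function with compact support.

In this section put $h=y-x$, $d=|h|$, and
$$W(t)=au(t)-(1-a)v(t+h)-\tfrac12,$$
$$R(z)=W(x+z)-W(x)-W'(x)z,\qquad U(z)=u(x+z)-u(x)-u'(x)z.$$
Every admissible kernel gives the lower bound
$$J\ge\int\Big[R(z)k(y,z)+aU(z)\big(k(x,z)-k(y,z)\big)\Big]\nu(dz).\tag{16}$$
In Steps 1–3 the kernels depend only on $z$, so the second term vanishes.

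**Step 1: $a\to1/2$, $x,y\to0$, and $W'(x)$ is bounded.**

Take $k=0$. The choices $g=\pm1$ give $a\to1/2$. The choices $g=\pm\sin(\cdot-y)$ then give $h\to0$. Since $W$ is uniformly bounded, using fixed small bumps on $(1/4,1/2)$ and $(-1/2,-1/4)$ in (16) shows that $W'(x)$ is bounded.

Now $W\to-\frac12\min(|t|,1)^\theta$ uniformly. Suppose that $x\to x_0\ne0$. Then $W'(x)$ tends to the derivative of $-\frac12|t|^\theta$ at $x_0$. This function is strictly convex on each half-line, so $R$ has a positive limit strictly between $0$ and $-x_0/2$. A fixed small bump there contradicts $J\to0$. Hence $x\to0$.

Set
$$X=d^{1/(m+1)},\qquad\Delta(t)=\Phi(t+h)-\Phi(t).$$
For small $t\neq0,-h$, we have $W(t)=F(t,\Phi(t))$, where
$$F(t,\vartheta)=a|t|^\theta\big(\sin\vartheta-\tfrac12\big)-(1-a)|t+h|^\theta\big(\sin(\vartheta+\Delta(t))+\tfrac12\big).\tag{17}$$

**Step 2: we may assume that $h\ne0$ and $x/X\to\tau_0\in\mathbb R$.**

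Otherwise $X/|x|\to0$. Then $h/x\to0$, and $\Delta(x\tau)\to0$ uniformly for $\tau\in[1/4,1]$. By (17),
$$|x|^{-\theta}W(x\tau)\to-\tau^\theta/2$$
uniformly on that interval. Since $W'(x)$ is bounded and $\theta<1$, it follows that $R(z)\ge c|x|^\theta$ for $z/x\in(-3/4,-1/2)$.

Take $k(z)=\chi(z/x)$, with a fixed small bump $\chi$ on $(-3/4,-1/2)$. Then (16) gives $J\ge c|x|^{\theta-\sigma}\to\infty$, a contradiction.

**Step 3: $\tau_0\ne0$, and $|\cos\Phi(x)|$ stays away from zero.**

We may assume that $h$ has constant sign. Locally uniformly in $\tau\ne0$,
$$\Delta(X\tau)\to\Delta_0(\tau):=-m\operatorname{sgn}(h\tau)|\tau|^{-m-1},$$
and therefore
$$X^{-\theta}W(X\tau)=|\tau|^\theta\Big(-\sin\frac{\Delta_0(\tau)}2\,\cos\Big(\Phi(X\tau)+\frac{\Delta_0(\tau)}2\Big)-\frac12\Big)+o(1).\tag{18}$$
Define
$$H(\tau)=|\tau|^\theta\Big(\Big|\sin\frac{\Delta_0(\tau)}2\Big|-\frac12\Big),\qquad H(0)=0.$$
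This function is even and continuous, tends to $-\infty$ at infinity, and has a positive maximum $H_*$. We have
$$\limsup X^{-\theta}W(x)\le H(\tau_0).$$
For $\tau_0\ne0$ this follows from (18). For $\tau_0=0$ it follows from $|W(x)|\le C(|x|+d)^\theta$.

We claim that $X^{-\theta}W(x)\to H_*$. If not, then $X^{-\theta}W(x)\le H_*-3\eta$ along a subsequence, for some $\eta>0$. Since $H$ is even, it has a maximum point different from $\tau_0$. By (18), there are a compact interval $I$ around that point, avoiding $0$ and $\tau_0$, and an arc $I'\subset\mathbb R/2\pi\mathbb Z$, such that eventually
$$W(t)\ge(H_*-\eta)X^\theta\qquad\text{whenever }t/X\in I\text{ and }\Phi(t)\in I'.$$
Take bumps $\chi_1$ on $I$ and $\chi_2$ on $I'$, and put
$$k(z)=cX^{mN}\chi_1\big((x+z)/X\big)\,\chi_2\big(\Phi(x+z)\big).$$
On its support, $|z|\asymp X$ and $R(z)\ge\eta X^\theta$. Each derivative in $z$ costs at most $CX^{-m-1}$, so $k$ is admissible for a small fixed $c$. By periodic averaging, $\int\chi_1(\tau)\chi_2(X^{-m}|\tau|^{-m})\,d\tau$ has a positive limit. Hence (16) and (15) give
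$$J\ge cX^{\theta+mN-\sigma}\to\infty.$$
This contradiction proves the claim.

It follows that $H(\tau_0)=H_*$, so $\tau_0\ne0$ and $H'(\tau_0)=0$. If $|\sin(\Delta_0(\tau_0)/2)|$ were equal to $1$, we would have $H'(\tau_0)=\theta H_*/\tau_0\ne0$. Thus $\cos(\Delta_0(\tau_0)/2)\ne0$.

The claim and (18) also force $|\cos(\Phi(x)+\Delta_0(\tau_0)/2)|\to1$. Consequently,
$$|\cos\Phi(x)|\to|\cos(\Delta_0(\tau_0)/2)|>0.$$

**Step 4: a jump by one period.**

We now have $|x|\asymp X$ and $|\Phi'(x)|\asymp1/d$. For $|t-x|\le|x|/2$ and $i\le2$,
$$|\Delta^{(i)}(t)|\le CdX^{-m-1-i}=CX^{-i}.$$
Therefore, on this interval,
$$|\partial_t^i\partial_\vartheta^jF|\le CX^{\theta-i}\qquad(i+j\le2).\tag{19}$$

Write $F_\vartheta=\partial_\vartheta F(x,\Phi(x))$, and choose $\varsigma\in\{-1,1\}$ with $\varsigma F_\vartheta\le0$. Let $\kappa=\varepsilon d^\mu$, where $\varepsilon\in(0,1)$ will be fixed below. Consider the interval of jumps
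$$I_*=\{z:\ |\Phi'(x)z-2\pi\varsigma|\le\kappa\}.$$
It has length comparable to $\kappa d$, and $|z|\asymp d$ on it. By (15), $d/X=X^m=o(\kappa)$.

For $z\in I_*$, put $\zeta=\Phi(x+z)-\Phi(x)-2\pi\varsigma$. Taylor's formula gives
$$\zeta-\Phi'(x)z=-2\pi\varsigma+O(X^m),$$
so $|\zeta|\le2\kappa$ eventually. By periodicity, $W(x+z)=F(x+z,\Phi(x)+\zeta)$. Expand this using (19), and subtract $W(x)+W'(x)z$. The terms containing $\partial_tF$ cancel, leaving
$$R(z)=\big(-2\pi\varsigma+o(1)\big)F_\vartheta+O(X^\theta\kappa^2)\ge-C_0X^\theta\kappa^2.\tag{20}$$
The same computation for $|t|^\theta(\sin\vartheta-\frac12)$ gives
$$U(z)=\big(-2\pi\varsigma+o(1)\big)|x|^\theta\cos\Phi(x)+O(X^\theta\kappa^2).$$
By Step 3, for small $\varepsilon$ the function $U$ eventually has constant sign on $I_*$, and
$$|U|\ge c_0X^\theta\quad\text{on }I_*.\tag{21}$$
The constants $c_0$ and $C_0$ do not depend on $\varepsilon$.

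Let $s=d^{1-2\mu}$, fix a bump $\chi$ on $(-1,1)$, and define
$$k(t,z)=c_\varepsilon\,s^p\,\chi\Big(\frac{\Phi'(x)z-2\pi\varsigma}\kappa\Big)\Big(2\pm\sin\frac{t-y}s\Big).$$
Choose the sign so that $U(z)\big(k(x,z)-k(y,z)\big)\ge0$.

This kernel is admissible for a small fixed $c_\varepsilon$. Indeed, $k^{1/p}$ has Lipschitz constant at most $Cc_\varepsilon^{1/p}$ in $t$. For $j\le N$, by (14),
$$|z|^j|\partial_z^jk|\le Cc_\varepsilon s^p\kappa^{-N}\le Cc_\varepsilon\varepsilon^{-N}.$$
When $p=2$ and $N=0$, we have $s=1$, so also $|\partial_t^jk|\le k$ for all $j$.

Since $d/s=d^{2\mu}\le1$, we have $|\sin((x-y)/s)|\ge d^{2\mu}/2$. Eventually $a\ge1/4$. Inserting (20) and (21) into (16), we obtain
$$J\ge c_\varepsilon s^pX^\theta d^{2\mu}\Big(\frac{c_0}8-2C_0\varepsilon^2\Big)\int\chi\Big(\frac{\Phi'(x)z-2\pi\varsigma}\kappa\Big)\nu(dz).$$
Fix $\varepsilon$ so that the bracket is positive. The integral is comparable to $\kappa d^{-\sigma}$. By (14) and (15),
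$$J\ge cX^\theta d^{\,p(1-2\mu)+3\mu-\sigma}=cX^{\theta-(m+1)(\sigma-q)}\to\infty.$$
This contradiction proves Proposition 8. ∎

### 5.3 The equation

Choose $J_0>0$ with $J\ge2J_0$ everywhere. For fixed $x,y\in\Omega_*$, the set
$$\big\{\big(L_ku(x)+g(x),\ -L_kv(y)-g(y)\big):\ (k,g)\in\mathcal C\big\}\subset\mathbb R^2$$
is convex. It meets the quadrant $(J_0,\infty)^2$, since otherwise a separating line would give some $a\in[0,1]$ with $J(x,y,a)\le J_0$. Hence there is $(k^{yx},g^{yx})\in\mathcal C$ with
$$L_{k^{yx}}u(x)+g^{yx}(x)>J_0,\qquad L_{k^{yx}}v(y)+g^{yx}(y)<-J_0.\tag{22}$$

Choose $\lambda>0$ with $\lambda\max(\|u\|_\infty,\|v\|_\infty)\le J_0$, and consider
$$\sup_{\alpha\in\Omega_*}\inf_{\beta\in\Omega_*}\big\{-L_{k^{\alpha\beta}}w+\lambda w-g^{\alpha\beta}\big\}=0\quad\text{in }(-1,1).$$
At $x\in\Omega_*$, answer every $\alpha$ with $\beta=x$. By (22), $u$ satisfies the subsolution inequality classically at $x$. At $y\in\Omega_*$, choose $\alpha=y$. By (22), $v$ satisfies the supersolution inequality classically at $y$.

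The classical inequalities imply the viscosity inequalities at these points, because the kernels are nonnegative. At $0$ there are no test functions. This proves Theorem 2 for $n=1$.

For $n\ge2$, regard $u$, $v$ and $g^{\alpha\beta}$ as functions of $x_1$. Write $z=(z_1,z')$, and take a bump $\chi$ of integral one on the unit ball of $\mathbb R^{n-1}$. Replace each kernel $k$ by
$$\tilde k(x,z)=k(x_1,z_1)\,\Big(\frac{|z|}{|z_1|}\Big)^{n+\sigma}\chi\Big(\frac{z'}{|z_1|}\Big),$$
with value zero where $z_1=0$. The extra factor is smooth away from the origin, homogeneous of degree zero, and supported where $|z'|\le|z_1|$. Thus $\tilde k$ is supported in $|z|<1$ and satisfies (K1) and (K2) with uniform constants. Any bounds $|\partial_x^jk|\le k$ are preserved.

Integrating in $z'$ shows that $L_{\tilde k}$ acts on functions of $x_1$ as the one-dimensional operator $L_k$. There are no test functions at points with $x_1=0$. The preceding verification therefore applies in $(-1,1)\times\mathbb R^{n-1}$. ∎
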